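\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pee}{\mathbb P}
\newcommand{\db}{\bar\partial}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\dv}{{\rm div}\,}

\numberwithin{equation}{section}

\begin{document}
\title[Gromov widths of simply connected four-manifolds]
{The Gromov widths of simply connected four-manifolds with $b^+>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Gromov width of a closed simply connected symplectic four-manifold is not determined by its homeomorphism type, its symplectic class and its Seiberg-Witten invariants. For every $N$, we also construct a simply connected minimal symplectic four-manifold with $b^+>1$ in which $N$ disjoint symplectic balls never fill more than $99.96\%$ of the volume. The obstruction is a Milnor-Wood inequality in the complement of a link of symplectic tori. We apply it to holomorphic curves which the Gromov invariants do not detect, and which are found by a Borsuk-Ulam argument on a Lefschetz fibration.
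\end{abstract}

\maketitle

\section{\bf Introduction}

Holomorphic curves were first applied to symplectic ball packing by Gromov \cite{Gro} and by McDuff and Polterovich \cite{MP}. With Taubes's work \cite{Ta1} as input, Biran \cite{Bi1} solved the packing problem for a class of four-manifolds containing all the simply connected ones with $b^+=1$. His answer depends only on the symplectic class and the exceptional classes, and the only obstruction is the volume unless the manifold is rational or ruled. When $b^+>1$, the Gromov invariants used in this method are zero. On a K\"ahler surface, their vanishing is explained by the holomorphic two-forms \cite{LP, KL}. The known results for $b^+>1$ are on the flexible side. Many small balls fill the volume \cite{Bi2, BHO}, and packings of linear tori and of K\"ahler K3 surfaces are unobstructed \cite{LMS, EV}. Schlenk \cite{Sch} asked which manifolds can be fully filled by one ball. McDuff and Salamon \cite[Problem 46]{MS} asked whether cohomologous forms can have different Gromov widths, and Ning \cite{Nin} gave examples in dimension at least six.

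We prove that neither part of Biran's answer extends to simply connected four-manifolds with $b^+>1$. Let $B^4(a)$ be the closed ball of capacity $a$ and volume $a^2/2$. The Gromov width $w(X,\omega)$ is the supremum of the $a$ for which $B^4(a)$ embeds symplectically in $(X, \omega)$.

\begin{theorem} \label{ThmWidth}
There exist a closed simply connected four-manifold $X$ with $b^+>1$, deformation equivalent symplectic forms $\omega_0, \omega_1$ on $X$, and an orientation-preserving homeomorphism $h$ of $X$ such that
\begin{enumerate}
\item[{\rm (i)}] $h^*[\omega_0]=[\omega_1]$, and $h^*$ fixes the canonical class and every Seiberg-Witten basic class;
\item[{\rm (ii)}] $w(X,\omega_0)<w(X,\omega_1)$.
\end{enumerate}
\end{theorem}

We do not know whether $h$ can be taken to be a diffeomorphism, so this does not settle the four-dimensional case of the problem of McDuff and Salamon. The form $\omega_0$ is provided by the proof of the next result.

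\begin{theorem} \label{ThmPack}
For every $N \ge 1$, there exists a closed simply connected minimal symplectic four-manifold $(X,\omega_0)$ with $b^+>1$ in which any $N$ disjoint symplectic balls, of arbitrary sizes, fill less than $0.9996$ of the volume.
\end{theorem}

Both theorems rest on an inequality for symplectic classes. Let $\cT$ be a closed, possibly disconnected, surface in a closed four-manifold $M$. We call $e \in H^2(M,\R)$ {\it $\cT$-bounded} if $e$ vanishes on each component of $\cT$ and
$$
|e \cdot u_*[\Sigma]| \le \max(0,\, 2g-2+q)
$$
for every continuous map $u: \Sigma \to M$ from a closed connected oriented surface of genus $g$ such that $u^{-1}(\cT)$ consists of $q<\infty$ points.

\begin{theorem} \label{ThmIneq}
Let $(M,\Omega)$ be a closed symplectic four-manifold with $b^+>1$ and canonical class $K$. Let $\cT$ be a disjoint union of symplectic tori of square zero whose classes span a space of dimension $b^+-1$. Let $C$ be a connected symplectic surface disjoint from $\cT$ with
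$$
C^2>0, \qquad (\Omega \cdot C)^2 > \Omega^2\, C^2.
$$
Assume that $C$ and the tori are orthogonal to the exceptional classes, and let $e$ be $\cT$-bounded. Then there is a real number $c$ with $c^2C^2 \le \Omega^2$ such that $P=\Omega+cC$ satisfies
$$
|e \cdot P| \le (2K+2C+3\cT) \cdot P.
$$
\end{theorem}

Kronheimer \cite{Kro} related the complexity of surfaces to symplectic classes on products of a circle and a three-manifold, by gauge theory. Our proof of Theorem~\ref{ThmIneq} uses instead the description of curves as families of divisors on a Lefschetz fibration, due to Donaldson and Smith \cite{DS, Smi} (see also \cite{ST, Us1}). Certain closed two-forms take the place of the holomorphic ones, and give at most $b^+-1$ real obstructions to the existence of a curve in a given class. We remove these obstructions by letting the class vary. To do so, we force copies of $C$ and of the tori to split off one condition at a time, in the spirit of \cite{CH}, and apply a finite-dimensional approximation as in \cite{Fur}. In our examples $X$ is simply connected, but the complement of the tori maps to a hyperbolic surface. The isotopy class of the tori survives every symplectic deformation, and this is the information which the Seiberg-Witten invariants miss.

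The plan is the following. After the preliminaries in \S 2, we construct the two-forms and the equation for divisors in \S 3. Theorem~\ref{ThmIneq} is proved in \S 4. The manifolds $X$ are built in \S 5, and Theorems~\ref{ThmPack} and \ref{ThmWidth} are deduced in \S 6.

\section{\bf Gromov invariants and a fixed point lemma}

This section collects the facts about Gromov invariants that we need, together with a topological lemma. We identify $H_2$ with $H^2$, and use the same letter for a surface or a closed form and for its class. Put $d(A)=(A^2-K\cdot A)/2$.

Let $M$ be a closed symplectic four-manifold with $b^+>1$. Then $M$ contains no homologically essential embedded sphere of non-negative square. The {\it exceptional classes} are the classes $E'$ of embedded spheres with $(E')^2=K \cdot E'=-1$. They are the classes created in blowing up a minimal model, so they are pairwise orthogonal \cite{Ta1, Li}.

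Assume in addition that $M$ is simply connected. Taubes's invariant $\Gr$ has the following properties \cite{Ta1, Ta2}.
\begin{enumerate}
\item[(G1)] $\Gr(A)=\pm {\rm SW}(2A-K)$. In particular, $\Gr$ has finite support, $\Gr(0)=1$ and $\Gr(K-A)=\pm\Gr(A)$. It is preserved by deformation and by pull-back to a blow-up. If $\Gr(A) \ne 0$, then $d(A)=0$.
\item[(G2)] Let $d(A)=0$, let $A$ be orthogonal to the exceptional classes, and let $J$ be a generic tame almost complex structure. Then $\Gr(A)$ is a weighted count of the collections, with total class $A$, of disjoint connected embedded $J$-holomorphic curves $\Sigma$ satisfying $\Sigma^2=g(\Sigma)-1 \ge 0$. Only tori can have multiplicity greater than one. The weight is a product over the components, and a component of multiplicity one contributes $\pm 1$.
\item[(G3)] Let $T$ be a symplectic torus of square zero. Knot surgery along $T$ with the trefoil is a symplectic sum which preserves the intersection lattice. It multiplies $\sum_A \Gr(A)t^A$ by $1+t^T+t^{2T}$ modulo $2$. See \cite{FS}, and \cite{Ta3}, \cite[\S 4]{Ni} for an arbitrary essential torus.
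\end{enumerate}

\begin{lemma} \label{LmaBU}
Let $\cK$ be a compact convex set in a Banach space. Let $\mathsf T: \mathbb H \to \mathbb H'$ be a real Fredholm operator of positive index, and let $\mathbb S$ be the unit sphere of $\mathbb H$. Let $\mathsf F: \cK \times \mathbb S \to \cK$ and $\mathsf G: \cK \times \mathbb S \to \mathbb H'$ be continuous, and respectively even and odd in the second variable. If $\mathsf G$ has relatively compact image, then there exists $(x,\sigma)$ with $\mathsf F(x,\sigma)=x$ and $\mathsf T\sigma+\mathsf G(x,\sigma)=0$.
\end{lemma}
\begin{proof}
Approximate $\mathsf F$ uniformly by an even map into the relative interior of a polytope $\cK' \subset \cK$, of dimension $a$ say. Approximate $\mathsf G$ by an odd map into a subspace $V'$ of finite dimension $n$ with $V'+{\rm im}\,\mathsf T=\mathbb H'$. Restrict $\sigma$ to an $(n+1)$-dimensional subspace of $\mathsf T^{-1}(V')$. Then $(x-\mathsf F,\, \mathsf T\sigma+\mathsf G)$ is a section of $\R^a \oplus \gamma^{\oplus n}$ over $\cK' \times \R\Pee^n$, where $\gamma$ is the tautological line bundle. Its first component is homotopic on $\partial \cK'$ to the outward radial field. So its relative Euler number is odd, and it has a zero. These approximate solutions subconverge, since $\mathsf T$ is proper on closed bounded sets.
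\end{proof}

\section{\bf Two-forms and divisors on Lefschetz fibrations}

Here we write the equation for a holomorphic curve as a perturbation of a linear equation, and identify its obstruction space.

Let $(M,\Omega)$ be a closed symplectic four-manifold with rational symplectic class and $m=b^+-1 \ge 1$. Let $S_1, \ldots, S_r$ be disjoint connected symplectic surfaces of non-negative square, with union $S$. By \cite{Don} and \cite[Proposition 2.9]{DS}, there is a Donaldson pencil of large degree whose blow-up $f: Y \to \Pee^1$ has the following property. The surface $S$ misses the critical points and the exceptional sections, and $f|_S$ is a branched covering with positively oriented local model $z=w^2$ at each branch point. The fibers of a Donaldson pencil of large degree are irreducible \cite{AMP}. Let $F$ be the fiber class, $g$ the fiber genus, and $E$ one of the exceptional sections. For $A \in H^2(M,\R) \subset H^2(Y,\R)$, the number $A \cdot F$ is a fixed positive multiple of $A \cdot \Omega$.

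Choose an almost complex structure $J$ on $Y$ for which $f$, $S$ and $E$ are holomorphic. We take $J$ integrable over a neighborhood of $\overline U$, where $U$ is a union of small discs around the critical values of $f$ and of $f|_S$ (compare \cite[\S 2]{DS}), and otherwise generic. Let $z$ be a coordinate on the base and $w$ a fiberwise holomorphic coordinate. A graph $w(z)$ is holomorphic if and only if $\partial_{\bar z}w=b(z,w)$, for a smooth function $b$.

\begin{lemma} \label{LmaGeneric}
An irreducible $J$-holomorphic curve $\Sigma$ either is an exceptional sphere, or satisfies $\Sigma^2 \ge 0$ and $\Sigma^2+K_Y \cdot \Sigma \ge 0$.
\end{lemma}
\begin{proof}
This is clear for $E$, the $S_i$ and the fibers. Any other curve meets the open set on which $J$ may be varied, so it is regular by the argument of \cite[Lemma 2.1]{Us1}. Hence its geometric genus $g'$ satisfies $K_Y \cdot \Sigma \le g'-1$. By adjunction, both inequalities hold unless $\Sigma$ is an embedded sphere with $\Sigma^2 \ge -1$. Such a sphere is exceptional.
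\end{proof}

A {\it $\db$-operator} on a fibration with complex fibers will mean an operator on sections of the local form $s \mapsto (\partial_{\bar z}s-\beta(z,s))d\bar z$, with $\beta$ continuous. The structure $J$ induces such an operator $\db_J$ on families $D=(D_z)$ of effective divisors in the smooth fibers. In terms of a local Weierstrass polynomial, $\db_J D=0$ means
$$
\partial_{\bar z} \prod_a (w-w_a) = -\sum_a b(z,w_a) \prod_{a' \ne a}(w-w_{a'}).
$$
Its solutions are the families cut out by $J$-holomorphic cycles without vertical components. This local statement is the correspondence of \cite[\S 2]{ST} and \cite[\S\S 1--2]{Us1}.

Let $\cW$ be the bundle over $\Pee^1$ with fibers $H^1(F_z,\mathcal O)$, where $F_z=f^{-1}(z)$. Let $L$ be a fiberwise holomorphic line bundle of fiber degree zero. Over the regular values, choose a metric on $L$ whose fiberwise Chern connection is flat, and extend this connection to a unitary one. The $(0,2)$-part of the curvature defines a $\cW$-valued $(0,1)$-form $\cD L$. It is independent of the choices and additive in $L$. Thus $\cD$ is a smooth $\db$-operator on the relative Jacobian. It induces a real-linear Cauchy-Riemann operator $\cD$ on $\cW$, which is the usual one over $U$ and so is defined on all of $\Pee^1$.

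The Abel-Jacobi map ${\rm AJ}(D)=\mathcal O(D-(\deg D)E)$ is smooth and fiberwise holomorphic. So for $\deg D=1$, we have
\begin{equation} \label{AJ}
\cD\, {\rm AJ}(D) = d{\rm AJ}(\db_J D)+\kappa(D),
\end{equation}
where $\kappa$ is a smooth section of $f^*(\cW \otimes \Lambda^{0,1})$ vanishing over $U$. By additivity and continuity, \eqref{AJ} holds in every degree with $\kappa(D)=\sum_{x \in D}\kappa(x)$.

By Serre duality, the dual of ${\rm coker}\,\cD$ consists of the fiberwise holomorphic $(2,0)$-forms $\varphi$ on $Y$ which annihilate the image of $\cD$ under the pairing $\langle \varphi, \beta \rangle=\frac{1}{2\pi}{\rm Re}\int_Y \varphi \wedge \beta$. These forms are smooth, and holomorphic over $U$.

\begin{lemma} \label{LmaForms}
Let $dA$ be an area form on $\Pee^1$. For each such $\varphi$, there is a function $u$, depending linearly on $\varphi$, such that
$$
\eta_\varphi={\rm Im}\,\varphi+u\, f^*dA
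$$
is closed. We have $\eta_\varphi \cdot F=\eta_\varphi \cdot E=0$, and $\eta_\varphi^2>0$ if $\varphi \ne 0$. If $L$ has fiber degree zero and is holomorphic over $U$, then $\langle \varphi, \cD L\rangle=\eta_\varphi \cdot c_1(L)$.
\end{lemma}
\begin{proof}
Since $\varphi$ is fiberwise holomorphic, $d\,{\rm Im}\,\varphi=f^*dA \wedge \zeta$ for a fiberwise closed one-form $\zeta$, which vanishes over $U$. The condition on $\varphi$ gives $\int {\rm Im}\,\varphi \wedge d\xi=0$ for every real fiberwise harmonic one-form $\xi$ supported over the regular values. Hence $\zeta$ is fiberwise exact. Define $u$ by $du=-\zeta$ on each fiber and $u|_E=0$. Then $\eta_\varphi$ is closed, and $u=0$ over $U$. The form $\eta_\varphi$ restricts to zero on $E$ and on the fibers, and $\eta_\varphi \wedge \eta_\varphi=\frac12 \varphi \wedge \bar\varphi$.

For the last assertion, use a connection on $L$ which is fiberwise flat outside $f^{-1}(U)$ and is a Chern connection over $U$. Its curvature has zero product with $u\,f^*dA$, and only its $(0,2)$-part pairs with $\varphi$.
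\end{proof}

The classes $\eta_\varphi$ form a positive definite subspace $H_0 \subset F^\perp$, and we identify ${\rm coker}\,\cD$ with $H_0^*$. Extend $H_0$ to a maximal positive definite subspace $H=H_0 \oplus H_1$ of $F^\perp$. Then $\dim H=m$. Since $\kappa$ is bounded, there is a norm on $H$ such that
\begin{equation} \label{Norm}
|\langle \varphi, \kappa(D) \rangle| \le \|v\| \deg D
\end{equation}
for every family $D$ and every $v \in H$ with $H_0$-component $\eta_\varphi$.

Next, let $A$ be an integral class with $l=A \cdot F>2g-2$. Choose a fiberwise holomorphic line bundle $L$ with $c_1(L)=A$ such that $L_0=L(-lE)$ is holomorphically trivial over $U$. Represent the elements $\alpha \in \cW_z$ linearly by $(0,1)$-forms supported near $E$ and away from $S$. This is possible because the fibers are irreducible. Let $L_\alpha$ be the corresponding deformation of $L|_{F_z}$. The spaces
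$$
\cE_{z,\alpha}=H^0(F_z,L_\alpha)
$$
form a vector bundle $\cE$ over the total space of $\cW$. It is holomorphic along each $\cW_z$ and over $U$. Over the regular values, $\Pee(\cE)$ is a covering of the relative symmetric product. We pull $\db_J$ back to $\Pee(\cE)$, and lift it to a $\C^*$-invariant $\db$-operator on $\cE \setminus 0 \to \Pee^1$ which is the usual one over $U$. Homogeneity extends it continuously to $\cE$. For a section $(\alpha,\sigma)$ with $\sigma \ne 0$, formula \eqref{AJ} shows that the $\cW$-component of $\db_J(\alpha,\sigma)$ is
\begin{equation} \label{Wpart}
\cD\alpha+\cD L_0-\kappa(\dv \sigma).
\end{equation}

A connection $\nabla$ on $\cE$ along the spaces $\cW_z$, compatible with the holomorphic structure, singles out the complementary component $\db_\nabla(\alpha,\sigma)$. Identify $\cE$ smoothly with the pull-back of $\cE_0=\cE|_{\alpha=0}$. Then
\begin{equation} \label{Epart}
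\db_\nabla(\alpha,\sigma)=\db_0\sigma+G_1(\alpha,d\alpha)\sigma+G_2(\alpha,\sigma).
\end{equation}
Here $\db_0$ is a complex-linear Cauchy-Riemann operator on $\cE_0$, the term $G_1$ is linear in $d\alpha$, and $G_2$ is continuous and homogeneous of degree one in $\sigma$. By the families index theorem (compare \cite{Smi}), the complex index of $\db_0$ is $d(A)+\chi$, where $\chi$ depends only on $Y$.

Let $Z=\sum n_iS_i$ with $n_i \ge 0$ and $(A-Z)\cdot F>2g-2$. The restriction map $\cE \to f_*(L|_Z)$ is onto, and its target does not depend on $\alpha$. Denote its kernel by $\cE(-Z)$. We call $\nabla$ {\it $Z$-adapted} if this map is parallel. Such connections exist, form a convex set, and are also $Z'$-adapted for $0 \le Z' \le Z$.

Fix $p>2$ and holomorphic structures on the line bundles $L(-jS_i)|_{S_i}$.

\begin{lemma} \label{LmaLayer}
Let $\nabla$ be $(j+1)S_i$-adapted. Let $(\alpha,\sigma)$ be a $W^{1,p}$ section of $\cE(-jS_i)$ with $\db_\nabla(\alpha,\sigma)=0$. Then the section $\psi$ of $L(-jS_i)|_{S_i}$ induced by $\sigma$ satisfies $|\db\psi| \le c_1|\psi|$. For fixed $A$, $i$ and $j$, the constant $c_1$ depends only on a bound for $\|\alpha\|_{C^0}$.
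\end{lemma}
\begin{proof}
The operator $\db_J$ preserves $\cE(-jS_i)$ because $S_i$ is holomorphic. By assumption $\db_J(\alpha,\sigma)$ is $\nabla$-horizontal, and $\psi$ is constant in the horizontal directions. So we may compute $\db\psi$ as if $\db_J(\alpha,\sigma)=0$. Over $U$ all the data are holomorphic, and the estimate is immediate. Elsewhere, at points with $\sigma \ne 0$, we have locally
$$
\psi=v\prod_a(w_0-w_a).
$$
Here $w_0$ is the branch of $S_i$ under consideration, the $w_a$ are the nearby points of $\dv \sigma-jS_i$, and $v$ is a smooth nowhere zero function of $(z,\alpha,\sigma)$, homogeneous of degree one in $\sigma$. The Weierstrass equation differentiates each factor $w_0-w_a$ into $b(z,w_0)-b(z,w_a)=O(|w_0-w_a|)$. The constants are uniform since $\Pee(\cE)$ is compact over a closed bounded set of $\alpha$. Finally, $d\psi=0$ almost everywhere on the zero set of $\sigma$.
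\end{proof}

To make such a $\psi$ vanish, one could prescribe more zeros than its degree. The next lemma achieves the same with the exact Riemann-Roch number of conditions.

\begin{lemma} \label{LmaForce}
Let $L'$ be a holomorphic line bundle of degree greater than $2g'-2$ on a closed Riemann surface of genus $g'$. Let $\mathcal P$ be the set of $W^{1,p}$ sections with $|\db\psi| \le c_1|\psi|$. Then there is a continuous odd map
$$
\Phi: \mathcal P \to \C^{\deg L'+1-g'}
$$
which vanishes only at $\psi=0$ and is bounded on bounded sets.
\end{lemma}
\begin{proof}
A non-zero $\psi \in \mathcal P$ has finitely many zeros by the similarity principle. So there is a unique $a \in L^\infty$ with $\db\psi=a\psi$. By uniqueness, $a$ depends continuously on $\psi$ in the weak-$*$ topology. Write $a=\db u+a_0$, with $a_0$ harmonic and $u$ of mean zero. The map $a \mapsto u \in C^0$ is compact, so $(u,a_0)$ depends continuously on $\psi$. Now $e^{-u}\psi \in \ker(\db-a_0)$. These kernels form a vector bundle of rank $\deg L'+1-g'$ over the vector space of harmonic forms. Let $\Phi(\psi)$ be the coordinate vector of $e^{-u}\psi$ in a trivialization, and put $\Phi(0)=0$.
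\end{proof}

\section{\bf Holomorphic curves near the null cone}

We keep the notation of \S 3. We first produce curves whose index is controlled by their intersections with the $S_i$, and then prove Theorem~\ref{ThmIneq}.

\begin{proposition} \label{PropCurves}
Let $v_1, \ldots, v_m$ be a basis of $H$. Let $R(s)=\Omega+\sum_i c_i(s)S_i$ depend continuously on $s \in [-1,1]^m$. Assume that
\begin{enumerate}
\item[{\rm (i)}] $R(s)^2=0$, $R(s)\cdot F>0$ and $R(s) \cdot S_i>0$ for all $s$ and $i$;
\item[{\rm (ii)}] $\pm v_j \cdot R(s)>\|v_j\|\, R(s)\cdot F$ whenever $s_j=\pm 1$.
\end{enumerate}
Then for every large $k$ with $k\Omega$ integral, there exist $s$ and a $J$-holomorphic cycle in a class $R_k \in k\Omega+\sum \Z S_i$ such that
$$
R_k=kR(s)+O(1), \qquad d(R_k) \le k\sum_i R(s)\cdot S_i+O(1).
$$
\end{proposition}
\begin{proof}
{\it Step 1: counting conditions.} Put $N_i=\lceil k\max c_i+\sqrt k\,\rceil$, $A=k\Omega+\sum N_iS_i$ and $y_i(s)=N_i-kc_i(s)$. Let $x_i$ be the piecewise linear function with
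$$
x_i(j)=2d(A)-2d(A-jS_i)
$$
at the integers $j$. Its slope on $[j,j+1]$ is $2\chi_{ij}$, where
$$
\chi_{ij}=(A-jS_i)\cdot S_i+1-g(S_i).
$$
By (i), these slopes are bounded below by a positive multiple of $k$ for $0 \le j \le \max y_i+\sqrt k$. As the $S_i$ are disjoint and $R(s)^2=0$,
$$
\sum_i x_i(y_i(s))=2d(A)-2d(kR(s))+O(1)=2d(A)+O(k).
$$
Put $\nu=2d(A)+2\chi-1$. After changing $y_1$ by a continuous function of size $O(1)$, we may therefore assume that
\begin{equation} \label{Count}
\sum_i x_i(y_i(s))=\nu-r.
\end{equation}
Let $Z(s)=\sum \lfloor y_i(s) \rfloor S_i$. Then $A-Z(s)=kR(s)+O(1)$. Rounding $y_i$ down lowers $x_i$ by at most $2kR(s)\cdot S_i+O(1)$. So \eqref{Count} gives
$$
d(A-Z(s)) \le k\sum_i R(s)\cdot S_i+O(1).
$$
It remains to find $s$ for which $A-Z(s)$ is represented by a cycle.

{\it Step 2: the equations.} Each point of the cube has a neighborhood on which $Z(s)$ is bounded above by one divisor $Z$ with $(A-Z)\cdot F>2g-2$. A partition of unity thus gives a continuous family of $Z(s)$-adapted connections $\nabla^s$. Let $\rho_\varepsilon:[0,\infty) \to [0,1]$ be a continuous function which vanishes near $0$ and equals $1$ on $[\varepsilon,\infty)$. Fix a complement $Q \cong H_0^*$ of the image of $\cD$ consisting of smooth forms, and a closed complement of $\ker \cD$ in $W^{1,p}$. Let $\mathbb S$ be the unit sphere of $W^{1,p}(\cE_0)$. For $\sigma \in \mathbb S$, the equation
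\begin{equation} \label{Relax}
\cD\alpha'+\cD L_0-\rho_\varepsilon(|\sigma|)\,\kappa(\dv\sigma)=\theta \in Q
\end{equation}
determines $\theta$, and $\alpha'$ in the chosen complement, as continuous functions of $(\alpha,\sigma)$ with respect to the $C^0$ norm. They are even in $\sigma$. Also, $\alpha'$ lies in a ball $\mathcal B \subset W^{1,p}$ which is independent of $\alpha$, $\sigma$ and $\varepsilon$. So the closed convex hull $\cK_\varepsilon$ of $\alpha'(\mathcal B \times \mathbb S)$ is compact. Extend $\theta$ to a functional on $H$ by $\theta(v)=k\,v\cdot R(s)$ for $v \in H_1$.

Consider the closed subset of $\cK_\varepsilon \times \mathbb S$ on which $\sigma$ vanishes along $jS_i$ and the induced section $\psi$ satisfies the estimate of Lemma~\ref{LmaLayer}. On this subset, Lemma~\ref{LmaForce} gives a bounded odd map $\Phi_{ij}$ to $\R^{2\chi_{ij}}$. By Tietze's theorem and antisymmetrization, we extend it to a bounded continuous odd map on $\cK_\varepsilon \times \mathbb S$. List the components of $\Phi_{i0}, \Phi_{i1}, \ldots$ consecutively, and multiply the $q$-th one by
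$$
\min\big(1, \max(0,\, x_i(y_i(s))-q+1)\big).
$$
By \eqref{Count}, at most $\nu$ of these weights are non-zero for each $s$. Apply to the whole weighted list a Vandermonde matrix with $\nu$ rows. Any $\nu$ of its columns are independent. So we obtain a map $\Phi(s,\alpha,\sigma) \in \R^\nu$ whose vanishing implies $\Phi_{ij}=0$ for all $i$ and all $j<\lfloor y_i(s) \rfloor$.

Now apply Lemma~\ref{LmaBU} to $\cK=[-1,1]^m \times \cK_\varepsilon$ and to $\mathsf T=(\db_0,0)$ with target $L^p \oplus \R^\nu$. This operator has real index one. Let $\mathsf G$ consist of the last two terms of \eqref{Epart} together with $\Phi$. Let $\mathsf F$ consist of the point of the cube nearest to $s-(\theta(v_1), \ldots, \theta(v_m))$, together with $\alpha'$. We obtain $(s,\alpha,\sigma)$ with $\alpha'=\alpha$, $\db_{\nabla^s}(\alpha,\sigma)=0$, $\Phi=0$ and
\begin{equation} \label{Sign}
\theta(v_j) \ge 0 \ \text{ if } s_j<1, \qquad \theta(v_j) \le 0 \ \text{ if } s_j>-1.
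\end{equation}
Lemmas~\ref{LmaLayer} and \ref{LmaForce} show, one copy of $S_i$ at a time, that $\sigma$ vanishes along $Z(s)$.

{\it Step 3: removing the obstruction.} Let $\varepsilon \to 0$. Along a subsequence, $Z=Z(s)$ is constant, $s$ and $\theta$ converge, and $(\alpha,\sigma)$ converges uniformly and weakly in $W^{1,p}$. The estimates of Step~1 persist for $Z$ and the limit $s$. By \eqref{Epart}, $\|\sigma\|_{W^{1,p}}$ is bounded by a constant times $\|\sigma\|_{C^0}$, so the limit $\sigma$ is non-zero. It satisfies $\db_{\nabla^s}(\alpha,\sigma)=0$, and so has finitely many zeros by the similarity principle. Hence \eqref{Sign} holds in the limit, and so does \eqref{Relax} with $\alpha'=\alpha$ and with $\rho_\varepsilon$ replaced by $1$.

Write $\dv \sigma=Z+D$. Since $Z$ is holomorphic, \eqref{AJ} gives $\cD\,{\rm AJ}(Z)=\kappa(Z)$. By Lemma~\ref{LmaForms},
$$
\theta(\eta_\varphi)=\eta_\varphi \cdot (A-Z)-\langle \varphi, \kappa(D) \rangle.
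$$
Therefore \eqref{Norm} yields
$$
|\theta(v_j)-k\,v_j \cdot R(s)| \le k\|v_j\|\,R(s)\cdot F+O(1).
$$
For large $k$, assumption (ii) and \eqref{Sign} exclude $s_j=\pm 1$. Thus $s$ is an interior point, and $\theta=0$. By \eqref{Wpart}, $\db_J(\alpha,\sigma)=0$ away from the zeros of $\sigma$.

Near a zero $z_0$, the similarity principle gives $\sigma=(z-z_0)^q\tilde\sigma$, with $\tilde\sigma$ a nowhere zero $W^{1,p}$ solution of the same equation. So $\dv\sigma$ extends to a solution of $\db_J=0$ over $\Pee^1$, which is cut out by a $J$-holomorphic cycle containing $Z$. Adding the fibers $qF_{z_0}$ gives the zero cycle of a section of $L$, whose class is $A$. Removing $Z$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmIneq}]
The hypotheses are open in $\Omega$ and the conclusion is closed, so we may assume that $\Omega$ is rational. Take the $S_i$ to be $C$ and the components of $\cT$. Let $\Lambda$ be the span of the tori, let $T$ be one of them, and put $\Lambda_0=\Lambda \cap \Omega^\perp$. Then $\dim \Lambda_0=m-1$. For $\lambda \in \Lambda_0$ and $|c| \le c_0=(\Omega^2/C^2)^{1/2}$, define
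$$
R(c,\lambda)=\Omega+cC-\frac{(\Omega+cC)^2}{2\,\Omega \cdot T}\,T+\lambda.
$$
Then $R^2=0$ and $R \cdot \Omega=(\Omega^2-c^2C^2)/2$. The class $R$ is positive on the tori. It is positive on $C$ because $\Omega \cdot C>c_0C^2$.

The orthogonal complement of $H$ in $F^\perp/F$ is negative definite, and $\Lambda_0$ is isotropic and does not contain $F$. So we can choose $v_2, \ldots, v_m \in H$ restricting to coordinates on $\Lambda_0$, and a non-zero $v_1 \in H$ orthogonal to $\Lambda_0$. The form on $(\Lambda_0+\R F)^\perp/(\Lambda_0+\R F)$ has exactly one positive direction. In this space $v_1$ has positive square, while the classes $R(\pm c_0,0)$ are null with product $-2c_0^2C^2<0$. Hence $v_1$ has opposite signs on them, and we may assume $\pm v_1 \cdot R(\pm c_0,0)>0$.

Restrict $c$ to an interval slightly smaller than $[-c_0,c_0]$. Then (i) of Proposition~\ref{PropCurves} holds, and so does (ii) for $j=1$, since $R \cdot F$ is small at the ends. Restrict $\lambda$ to a large cube. Then (ii) holds for $j \ge 2$, since $R \cdot F$ does not depend on $\lambda$. We obtain cycles in classes $R_k$.

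By Lemma~\ref{LmaGeneric}, we can write $R_k=R'+\sum q_jE_j$ and $R'=\sum m_a\Sigma_a$, where the $E_j$ are distinct exceptional spheres, $\Sigma_a^2 \ge 0$ and $\Sigma_a^2+K_Y\cdot\Sigma_a \ge 0$. Since $R_k \cdot E_j=k\Omega \cdot E_j \ge 0$,
$$
\sum_a m_a(\Sigma_a^2+K_Y \cdot \Sigma_a) \le (R')^2+K_Y \cdot R' \le R_k^2+K\cdot R_k.
$$
The spheres $E_j$ are disjoint from $\cT$, so $e \cdot E_j=0$. For each $\Sigma_a$ not contained in $\cT$, apply the boundedness of $e$ to its normalization, mapped to $M$. Adjunction and positivity of intersections give
$$
|e \cdot \Sigma_a| \le \Sigma_a^2+K_Y \cdot \Sigma_a+\Sigma_a \cdot \cT.
$$
This also holds for the components of $\cT$. Summing, we get
$$
|e \cdot R_k| \le 2d(R_k)+(2K+\cT)\cdot R_k \le k(2K+2C+3\cT)\cdot R(c,\lambda)+O(1).
$$
Divide by $k$ and pass to a convergent subsequence. The theorem follows, because $e$, $K$, $C$ and $\cT$ are orthogonal to $\Lambda$.
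\end{proof}

\section{\bf Simply connected manifolds with persistent tori}

In this section, we construct the manifolds $X$. We then show that every symplectic blow-up of $X$ carries surfaces $\cT$ and $C$ and a class $e$ of the kind required in Theorem~\ref{ThmIneq}.

Let $W$ be a hyperbolic surface of genus three, cut into a pair of pants and three one-holed tori $W_1,W_2,W_3$. Let $a_j,b_j \subset W_j$ be simple closed curves meeting once. For $n \ge 2$, let $\pi:B \to W$ be the cyclic covering of degree $n$ given by $a_j \mapsto 0$ and $b_j \mapsto 1$. The surface $B$ has genus $2n+1$. It consists of three $n$-holed tori $B_j=\pi^{-1}(W_j)$ and $n$ pairs of pants. For $\{j,j',j''\}=\{1,2,3\}$, let $\mathcal A_j$ be the following system of $2n+1$ disjoint, homologically independent curves:
\begin{enumerate}
\item[$\bullet$] one lift $\tilde a_j$ of a parallel copy of $a_j$, and $n-1$ of the boundary circles of $B_j$;
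\item[$\bullet$] the two connected curves $\pi^{-1}(b_{j'})$ and $\pi^{-1}(b_{j''})$;
\item[$\bullet$] for $1 \le i<n$, a loop passing through $B_{j'}$, the $i$-th pair of pants, $B_{j''}$ and the $(i+1)$-st pair of pants.
\end{enumerate}
Only $\tilde a_j$ meets the interior of $B_j$. The three systems together normally generate $\pi_1(B)$. Indeed, killing the curves of the first two kinds leaves the fundamental group of the complete bipartite graph $K_{3,n}$, which is killed by the curves of the third kind.

Give $B$ the pull-back metric, and orient it so that $\pi$ reverses orientation. Let $\omega_B$ and $\omega_W$ be the area forms divided by $2\pi$. On $V=B \times W$, the form $\omega=\omega_B+\omega_W$ represents $K_V$. The graph $\Gamma$ of $\pi$, oriented by $B$, is Lagrangian. We have
\begin{equation} \label{Numbers}
\Gamma^2=\omega_B \cdot \Gamma=4n, \qquad K_V^2=32n, \qquad \omega_B \cdot K_V=16n.
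\end{equation}
For each $j$ and each $\gamma \in \mathcal A_j$, take the tori $\gamma \times a_j$ and $\gamma' \times b_j$, where $\gamma'$ is a nearby parallel copy of $\gamma$. This gives disjoint, homologically independent Lagrangian tori $T_1, \ldots, T_{m_0}$, with $m_0=6(2n+1)=b^+(V)-1$. Exactly three of them meet $\Gamma$, namely $T_j=\tilde a_j' \times b_j$ for $j \le 3$. Each does so transversally in one point, which we make positive by a choice of orientation.

As in \cite[Lemma 1.6]{Gom}, choose a closed form $\eta$ which restricts to an area form on $\Gamma$ and to an area form of total area one on each $T_i$. Put $\mu=1/128$. For small $\delta>0$, all these surfaces are symplectic for
$$
\tau_\delta=\mu\omega+\delta\eta.
$$
We call a symplectic form $\tau$ on $V$ {\it admissible} if it is connected to the $\tau_\delta$ through symplectic forms for which every $T_i$ is symplectic.

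Let $\tau$ be admissible. Near $T_i$ it is a product form on $T^2 \times D^2$, with coordinates $(x,y) \in \R^2/\Z^2$ and polar angle $\vartheta$ on the disc. At three different radii, take the symplectic tori
$$
\vartheta=0, \qquad \vartheta=2\pi x, \qquad \vartheta=2\pi y.
$$
Each has area $\tau \cdot T_i$. Their classes $A_{i0},A_{i1},A_{i2}$ form a basis of $H_2(T^2 \times S^1,\Z)$. The differences $A_{i1}-A_{i0}$ and $A_{i2}-A_{i0}$ are represented by Lagrangian {\it rim tori}.

Form the symplectic sum \cite{Gom} of $V$ along each $T_i$ with a rational elliptic surface $E(1)$ along a fiber. Then perform trefoil surgery on some of the $3m_0$ tori just described, framed by their inward push-offs. We specify which ones in Lemma~\ref{LmaTop}. The result is a manifold $X$ with a symplectic form $\hat\tau$, whose deformation class does not depend on $\tau$. Fix disjoint tubular neighborhoods of the $T_i$, with complement $V^\circ$, and write
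$$
X=V^\circ \cup G_1 \cup \cdots \cup G_{m_0}.
$$

The pieces glued in can have arbitrarily small volume. On $E(1)$ we use K\"ahler classes near a multiple of a conic class, and on the trefoil pieces we use Thurston forms with small fibers. So $\hat\tau^2$ can be made arbitrarily close to $\tau^2$. The sum formulas give
\begin{equation} \label{SumK}
K_X^2=32n, \qquad \hat\tau \cdot K_X=\tau \cdot K_V+\sum_i q_i\, \tau \cdot T_i,
\end{equation}
with integers $1 \le q_i \le 7$ independent of $\tau$. The manifold $X$ is minimal by Usher's theorem on symplectic sums \cite{Us2}, since no summand is a sphere bundle or contains an exceptional sphere disjoint from the gluing torus.

\begin{lemma} \label{LmaTop}
\begin{enumerate}
\item[{\rm (i)}] $X$ and the $G_i$ are simply connected.
\item[{\rm (ii)}] The classes $A_{it}$ are primitive and distinct, and span a subspace $\Lambda$ of dimension $b^+(X)-1$. A class in $H_2(G_{i'})$ with image $A_{it}$ in $H_2(X)$ exists only for $i'=i$, and is then unique.
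\item[{\rm (iii)}] The trefoil surgeries can be chosen so that every $\Gr(A_{it})$ is odd.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The complement of a fiber in $E(1)$ is simply connected. Enlarge it outward past the three radii in turn. Each time, the inward push-off of the next torus lies in a simply connected region. If a trefoil piece is inserted, this push-off normally generates its fundamental group, which contains the meridian of the torus. So $\pi_1(G_i)=1$ by van Kampen's theorem. The loops on the $T_i$ normally generate $\pi_1(V)$, and hence $\pi_1(X)=1$.

(ii) By (i), $H_2(\partial G_i)$ injects into $H_2(G_i)$. It is the radical of the intersection form of $G_i$, which is negative semidefinite as it is for a fiber complement in $E(1)$. By Mayer-Vietoris, a relation among the $A_{it}$ in $X$ already holds in $V^\circ$. By duality, the relations are the restrictions to $\partial V^\circ$ of the elements of $H^1(V^\circ,\R)=H^1(V,\R)$. They involve only rim tori. A non-zero element of $H^1(V,\R)$ is non-zero on at least two of the $T_i$, so a non-trivial relation involves at least two indices $i$. This proves distinctness and the last assertion, and gives $\dim \Lambda=3m_0-b_1(V)$.

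Each sum with $E(1)$ raises the Euler characteristic plus the signature by four. So $b^+(X)=3m_0+1-b_1(V)$. Finally, a surface in $V$ having intersection number one with $T_i$ can be capped off inside the pieces $G_{i'}$. The resulting class has intersection number one with each $A_{it}$.

(iii) All the $A_{it}$ have $\hat\tau_\delta$-area $\delta$, and $\Gr$ vanishes on non-zero classes of non-positive area. By (G3), surgery on one of the tori changes the parity of $\Gr$ in its own class, and in no other class $A_{it}$. We perform it exactly on those tori whose invariant is even.
\end{proof}

Homotope the projection $V \to B$ to a smooth map $\phi$ which sends the neighborhood of each $T_i$ into a simple closed geodesic $\gamma_i$. The form $\phi^*\omega_B$ is supported in $V^\circ$, so it defines a class $e \in H^2(X,\R)$. We have
\begin{equation} \label{Eclass}
e \perp \Lambda, \qquad e \cdot K_X=16n, \qquad e \cdot \hat\tau=\omega_B \cdot \tau.
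\end{equation}

Let $(M,\Omega)$ be the blow-up of $(X,\hat\tau)$ along any finite collection of disjoint symplectic balls, and let $J$ be a generic $\Omega$-tame almost complex structure.

\begin{lemma} \label{LmaTori}
There are disjoint embedded $J$-holomorphic tori in $M$, one in each class $A_{it}$, such that $e$ is $\cT$-bounded for their union $\cT$.
\end{lemma}
\begin{proof}
Shrink the balls, move them into $V^\circ$, and deform $\hat\tau$ to $\hat\tau_{\delta'}$. We keep the final balls of a fixed size, and take $\delta'$ very small. The surgeries then take place well inside the $G_i$. So there is a generic tame structure $J_0$ which is close to a fixed one on a neighborhood of the blow-up of $V^\circ$. By monotonicity, every $J_0$-holomorphic curve of area at most $\delta'$ lies in $\bigcup G_i$. A component of non-negative square has its class in the radical of some $H_2(G_i)$, so its area is a positive integer multiple of $\delta'$. Thus every collection counted by $\Gr(A_{it})$ is a single torus of multiplicity one. By Lemma~\ref{LmaTop}, the number of these tori is odd, and each represents $A_{it}$ in $H_2(G_i)$.

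Join $J_0$ to $J_1=J$ by a generic path $J_\theta$ tamed by the deformation. As $A_{it}$ is primitive, the embedded $J_\theta$-holomorphic tori in this class form a compact one-dimensional cobordism \cite{Ta2}. For a generic path, so does the fiber product of these $3m_0$ cobordisms over $[0,1]$. It has an odd number of points over $\theta=0$, so one of its arcs joins $\theta=0$ to $\theta=1$. Along this arc the tori are pairwise disjoint, by positivity of intersections. We obtain a $J$-holomorphic link $\cT$ which is ambient isotopic to a $J_0$-holomorphic link $\cT_0$.

It suffices to show that $e$ is $\cT_0$-bounded. The components of $\cT_0 \cap G_i$ generate the image of $H_2(\partial G_i,\Z)$ in $H_2(G_i,\Z)$. By duality, the restriction
$$
H^1(G_i \setminus \cT_0,\Z) \to H^1(\partial G_i,\Z)
$$
is onto. Hence $\phi:\partial G_i \to \gamma_i$ extends to a map $G_i \setminus \cT_0 \to \gamma_i$, and we get a map $\phi: M \setminus \cT_0 \to B$. Let $u:\Sigma \to M$ meet $\cT_0$ in $q$ points, and let $\Sigma^\circ$ be the complement of small discs around them. Then $\phi \circ u$ sends $\partial\Sigma^\circ$ into closed geodesics. The Milnor-Wood inequality for surfaces with boundary (see \cite{BIW}) bounds its signed area by $2\pi\max(0,-\chi(\Sigma^\circ))$. This signed area is $2\pi\, e \cdot u_*[\Sigma]$.
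\end{proof}

Among the classes on $X$ with positive square and non-zero Gromov invariant, let $C$ be one of least $\hat\tau$-area. Such classes exist, since $K_X$ is one.

\begin{lemma} \label{LmaC}
Every class $A$ on $X$ with $\Gr(A) \ne 0$ lies in $\Lambda$ or in $K_X+\Lambda$. The class $C$ is represented in $M$ by a connected embedded $J$-holomorphic curve disjoint from $\cT$.
\end{lemma}
\begin{proof}
The adjunction inequality for the tori gives $A \perp \Lambda$. By (G1) and (G2), $A$ and $K_X-A$ are orthogonal and have non-negative squares, and their sum has positive square. The form on $\Lambda^\perp/\Lambda$ has exactly one positive direction. So one of the two classes lies in $\Lambda$.

Consider a collection counted by $\Gr(C')$ on $M$, where $C' \in C+\Lambda$. Its components meet the tori of Lemma~\ref{LmaTori} non-negatively, so each of them is orthogonal to $\Lambda$. As before, exactly one has positive square and the others lie in $\Lambda$. Let $N(C'')$ be the signed count of connected embedded curves in a class $C'' \in C+\Lambda$. Any such curve is disjoint from any collection with class in $\Lambda$. So (G2) gives
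$$
\Gr(C')=\sum_{C''} N(C'')\,\Gr(C'-C'').
$$
By induction on the area, $N(C'')=0$ whenever $C''$ has smaller area than $C$. Hence $N(C)=\Gr(C) \ne 0$. The resulting curve misses $\cT$ because $C \perp \Lambda$.
\end{proof}

\section{\bf Gromov widths of the manifolds $X$}

We now combine Theorem~\ref{ThmIneq} with the results of \S 5. Below, the constants in $O(\delta)$ may depend on $n$. Those in $O(1)$ are absolute, provided that $\delta$ is small in terms of $n$.

\subsection{\bf Proof of Theorem~\ref{ThmPack}}

By \cite[Lemma 2.3]{Gom}, we can isotope $\Gamma$ slightly through $\tau_\delta$-symplectic surfaces so that it meets $T_1,T_2,T_3$ orthogonally. Since $\Gamma^2>0$, inflation \cite{McD} gives a closed form $\beta$ dual to $\Gamma$ and non-negative on the $T_i$, such that $\tau_\delta+t\beta$ is symplectic for all $t \ge 0$. Put
$$
\tau=\tau_\delta+(1-\delta)\beta, \qquad \omega_0=\hat\tau,
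$$
with glued pieces of volume $O(\delta)$. The tori $T_1,T_2,T_3$ have $\tau$-area one, and the others have area $\delta$. By \eqref{Numbers}, \eqref{SumK} and \eqref{Eclass},
\begin{equation} \label{Est1}
\begin{gathered}
\omega_0^2=4n+32n\mu^2+O(\delta), \qquad \omega_0 \cdot K_X=32n\mu+O(1), \\
e \cdot \omega_0=4n+16n\mu+O(\delta).
\end{gathered}
\end{equation}

For $0<t<1$, the form $\tau'=t\tau_\delta+(1-\delta)\beta$ is also admissible, so $\hat\tau' \cdot C>0$. The class $K_X-C$ belongs to a finite subset of $\Lambda$ independent of $\delta$, and $\omega_0-\hat\tau'$ is $O(\delta)$ on that subset. Thus
$$
\omega_0 \cdot C \ge (\omega_0-\hat\tau')\cdot K_X-O(\delta)=32n\mu(1-t)-O(\delta).
$$
Let $t \to 0$. Since $\Gr(K_X-C) \ne 0$, we obtain
\begin{equation} \label{Est2}
32n\mu-O(\delta) \le \omega_0 \cdot C \le \omega_0 \cdot K_X.
\end{equation}

\begin{proposition} \label{PropBound}
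Fix $N$, let $n$ be large in terms of $N$, and let $\delta$ be small. If $B^4(a_1), \ldots, B^4(a_N)$ embed disjointly and symplectically in $(X,\omega_0)$, then
$$
\sum_j a_j^2 \le \omega_0^2-\frac{(\omega_0 \cdot C)^2}{C^2} \le 4n+O(\delta).
$$
\end{proposition}
\begin{proof}
The second inequality follows from \eqref{Est1}, \eqref{Est2} and $C^2=32n$. Suppose that the first one fails. Then the class $\Omega=\omega_0-\sum a_jE_j$ of the blow-up satisfies $(\Omega \cdot C)^2>\Omega^2C^2$. Since $X$ is minimal, the $E_j$ are the only exceptional classes. By Lemmas~\ref{LmaTori} and \ref{LmaC}, Theorem~\ref{ThmIneq} applies. It gives a class $P=\Omega+cC$ with
$$
|c|<\frac{\omega_0 \cdot C}{32n}=\mu+O(1)/n.
$$
As $e \cdot C=16n$, we get $e \cdot P \ge 4n-O(1)$. On the other hand, $C \cdot P \le 2\,\omega_0 \cdot C$, while $\omega_0 \cdot (K_X-C)$ and $\omega_0 \cdot \cT$ are $O(1)$. Hence
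\begin{align*}
(2K_M+2C+3\cT)\cdot P
&=4\,C \cdot P+2\,\omega_0 \cdot (K_X-C)+3\,\omega_0 \cdot \cT+2\sum_j a_j \\
&\le 256n\mu+2\sum_j a_j+O(1).
\end{align*}
Now $256\mu=2$, and $\sum a_j \le (N\omega_0^2)^{1/2} \le (5nN)^{1/2}$. So Theorem~\ref{ThmIneq} gives $2n \le 2(5nN)^{1/2}+O(1)$, which is false for large $n$.
\end{proof}

By \eqref{Est1} and Proposition~\ref{PropBound}, the balls fill at most
$$
\frac{1}{1+8\mu^2}+O(\delta)=\frac{2048}{2049}+O(\delta)
$$
of the volume. This is less than $0.9996$ for small $\delta$. \qed

\subsection{\bf Proof of Theorem~\ref{ThmWidth}}

Fix $n$ as in Proposition~\ref{PropBound} for $N=1$, so that
\begin{equation} \label{Upper}
w(X,\omega_0)^2 \le 4n+O(\delta).
\end{equation}

For $j \le 3$, let $\xi_j$ be a closed bump one-form on $B$ dual to a curve which meets $\tilde a_j$ once and misses the other curves of $\mathcal A_j$. Let $\zeta_j$ be a closed bump one-form on $W_j$ dual to a parallel copy of $a_j$. With suitable signs, the form $\beta^*=\sum_j \xi_j \wedge \zeta_j$ is non-negative with integral one on $T_1,T_2,T_3$, and vanishes on the other $T_i$. Its class $\Gamma^*$ is integral, and $\Gamma-\Gamma^*$ is orthogonal to every $T_i$. Moreover, $\omega \wedge \beta^*=\beta^* \wedge \beta^*=0$.

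Choose closed forms $\beta_1$ and $\beta_2$, vanishing near all the $T_i$, in the classes $T_1$ and $\Gamma-\Gamma^*$. Fix $\delta_0>0$ such that $\mu\omega+t(\beta^*-\delta_0\beta_1)$ is symplectic for $0 \le t \le 1$. For small $\delta$, the form
$$
\tau^*=\tau_\delta+(1-\delta)\beta^*-\delta_0\beta_1-\delta\beta_2
$$
is admissible, and $[\tau]-[\tau^*]=\Gamma-\Gamma^*+\delta_0T_1$.

The forms $\tau$ and $\tau^*$ give each $T_i$ the same area. By the theorems of Moser and Weinstein, we may assume after an isotopy that they agree near the $T_i$. We then use identical surgeries for both. The difference $\omega_0-\hat\tau^*$ is dual to a cycle in the complement of the $T_i$. So its class is $\rho+\delta_0T$ plus a real combination of rim tori, where $T=A_{10}$ and $\rho \in H_2(V^\circ,\Z)$ is a lift of $\Gamma-\Gamma^*$. We have
$$
\rho \perp \Lambda, \qquad K_X \cdot \rho=0, \qquad \omega_0 \cdot T=1,
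$$
and \eqref{Numbers} gives
$$
\nu:=\omega_0 \cdot \rho-\tfrac12\rho^2=\tfrac12\Gamma^2+O(\delta)=2n+O(\delta).
$$

The rim tori can be taken to be disjoint and Lagrangian for $\hat\tau^*$. In Weinstein coordinates $(q,p)$ near such a torus, adding any multiple of a bump form $\chi(p)\,dp_1 \wedge dp_2$ preserves non-degeneracy. In this way we cancel the rim terms. Next, take a product neighborhood $T^2 \times D^2$ of a symplectic torus parallel to $T_1$, and increase the area of the disc by $\nu+\delta_0$. We obtain a symplectic form $\omega_1$, deformation equivalent to $\omega_0$, with
$$
[\omega_1]=[\omega_0]-\rho+\nu T.
$$
The manifold $(X,\omega_1)$ contains the product of a torus of area one and a disc of area $\nu+\delta_0 \ge 2$. Such a product can be fully filled by one ball \cite[\S\S 1 and 4]{LMS}. Therefore
$$
w(X,\omega_1)^2 \ge 2(\nu+\delta_0)=4n+2\delta_0-O(\delta).
$$
Together with \eqref{Upper}, this proves (ii) for small $\delta$.

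Finally, $\rho^2$ is even because $K_X \cdot \rho=0$. The Eichler transformation
$$
x \mapsto x-(x \cdot T)\rho+\big(x \cdot \rho-\tfrac12\rho^2\, (x \cdot T)\big)T
$$
is thus an isometry of $H^2(X,\Z)$. It sends $[\omega_0]$ to $[\omega_1]$, and fixes $K_X$ and $\Lambda$ pointwise. By Lemma~\ref{LmaC} and (G1), it fixes every basic class. By Freedman's theorem \cite{Fre}, it is induced by an orientation-preserving homeomorphism of $X$. This proves (i). \qed

\end{document}
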